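# Towers of 2-complexes detect the second $L^2$-Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wise conjectured that a finite 2-complex $Y$ has non-positive towers if and only if $b_2^{(2)}(Y)=0$. We prove "only if" for every $Y$. We prove "if" for all towers of complexes with locally indicable fundamental groups, and reduce the remaining case to contractible complexes. The main tool is a structure theorem for locally indicable groups. It also gives $b_1^{(2)}(G)\le b_1(G)-1$ for every non-trivial finitely generated locally indicable group $G$.

## 1. Introduction

Let $Y$ be a finite connected 2-complex, and let $b_2^{(2)}(Y)$ be the second $L^2$-Betti number of its universal cover. A *tower* $X\to Y$ is a composite of maps $W'\hookrightarrow\overline W\to W$, where $\overline W\to W$ is a connected covering and $W'$ is a finite connected subcomplex. It is a *$\mathbb Z$-tower* if each covering is trivial or infinite cyclic. It is *non-positive* if $\chi(X)\le0$ or $X$ is contractible.

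**Wise's conjecture** [AL, Conjecture 1.1]. *All towers over $Y$ are non-positive if and only if $b_2^{(2)}(Y)=0$.*

In [AL] the coverings are required to be regular. By Theorem B(1) this makes no difference to the conjecture.

**Previous results.** Avramidi and Lück [AL, Theorem 1.2] proved that if $b_2^{(2)}(Y)=0$, then a tower $X\to Y$ is non-positive provided that $\pi_1X$, $\pi_1Y$ and all deck groups are residually (amenable and locally indicable). For towers of complexes with locally indicable fundamental groups, they obtained this conclusion only under the conjecture that locally indicable groups are Lewin.

In the other direction, non-positive immersions imply homological coherence [JLi]. Fisher, Linton and Sánchez-Peralta [FLS] proved that homologically coherent, virtually RFRS groups of dimension two have $b_2^{(2)}=0$. Vanishing was also known for special families, such as torsion-free one-relator complexes and spines of aspherical 3-manifolds; see [AL].

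**New results.** The first theorem makes no assumption on fundamental groups.

**Theorem A.** *We have $b_2^{(2)}(Y)=0$ if and only if every $\mathbb Z$-tower $X\to Y$ with $\chi(X)>0$ is null-homotopic.*

**Theorem B.**

1. *If all $\mathbb Z$-towers over $Y$ are non-positive, then $b_2^{(2)}(Y)=0$ and all towers over $Y$ are non-positive.*
2. *Suppose $b_2^{(2)}(Y)=0$. A tower $X\to Y$ is non-positive if all its complexes have locally indicable fundamental group. It is also non-positive if its coverings are regular with locally indicable deck groups and $\pi_1X$ is not a non-trivial perfect group.*
3. *Suppose $b_2^{(2)}(Y)=0$. All towers over $Y$ are non-positive if and only if all $\mathbb Z$-towers over finite subcomplexes of the contractible complex $\widetilde Y$ are non-positive.*

Part (1) is one direction of Wise's conjecture in full. Part (2) contains [AL, Theorem 1.2] and makes the conditional result of [AL] unconditional. Towers are immersions, so Theorem A also shows that finite aspherical 2-complexes with non-positive immersions have $b_2^{(2)}=0$. This answers one direction of [JLi, Question 2].

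We do not prove the whole of Wise's conjecture. By (3), what remains would follow from the conjecture of Chemtov and Wise [CW] that contractible 2-complexes have non-positive towers. That conjecture implies Whitehead's asphericity conjecture. We also work only in characteristic zero.

Theorem A rests on the following result. We abbreviate "finitely generated" to f.g.

**Theorem C.** *Let $G\ne1$ be f.g. and locally indicable. There is a family of non-trivial f.g. subgroups $Z_i$ with $b_1^{(2)}(Z_i)=0$, such that $b_n^{(2)}(G)=\sum_i b_n^{(2)}(Z_i)$ for all $n\ge2$ and*
$$b_1^{(2)}(G)+\sum_i\big(b_1(Z_i)-1\big)+\dim\operatorname{coker}\Big(\bigoplus_iH_2(Z_i;\mathbb Q)\to H_2(G;\mathbb Q)\Big)\le b_1(G)-1 .$$

**Corollary D.** *For such $G$ we have $b_1^{(2)}(G)\le b_1(G)-1$, and every $L^2$-compressed f.g. subgroup of $G$ is $L^2$-independent.*

The inequality was known for weak Lewin groups [AL]. It implies the Osin–Thom conjecture [OT] for f.g. locally indicable groups, which fails without finite generation [FL]. The second assertion was known for free groups [J] and for torsion-free virtually free-by-cyclic groups [JKS]. It solves [JKS, Problem 2] for locally indicable groups.

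**Method and credit.** We study affine actions over the Linnell skew field. Cocycles of this kind and their stabilisers were used by Peterson and Thom [PT], and are related to the $L^2$-closures of [J]. Section 3 proves an induction principle for these actions. It combines Hughes's complexity induction, as developed in [DHS, JLo], with the tower arguments of [H, HS]. Sections 4 and 5 apply this principle, and Section 6 returns to 2-complexes. Lemma 2.2 uses the classical fact that Lipschitz functions preserve finite energy; compare [BK].

## 2. Affine actions

In Sections 2–5, all groups are subgroups of a fixed countable locally indicable group $G$. A $\Gamma$-module is a $\mathbb Q\Gamma$-module. An unadorned $\otimes$ is over $\mathbb Q$, with the diagonal action. A $\Gamma$-set is *cofinite* if it has finitely many orbits.

Let $\mathcal N(H)\subseteq\ell^2(H)\subseteq\mathcal U(H)$ be the group von Neumann algebra, its $L^2$-space and the algebra of affiliated operators [L, Chapter 8]. Let $D(H)$ be the division closure of $\mathbb QH$ in $\mathcal U(H)$, and put $D=D(G)$. By the Atiyah conjecture for locally indicable groups [JLo], **$D(H)$ is a skew field**. It is the skew subfield of $D$ generated by $\mathbb QH$, and $b_n^{(2)}(H)=\dim_DH_n(H;D)$.

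We use the standard identification $\operatorname{Tor}^\Gamma_n(D,V)\cong H_n(\Gamma;D\otimes V)$. Passing from $D(\Gamma)$ to $D$ changes $\operatorname{Tor}$ only by extension of scalars.

Finitely many elements of $\mathcal U(H)$ can be moved into $\mathcal N(H)$ by right multiplication by one element of $\mathcal N(H)$ that is invertible in $\mathcal U(H)$. Orthogonality in $\ell^2(G)$ therefore shows that
$$\text{the sum of the subspaces } gD(H),\ gH\in G/H,\text{ is direct.}\tag{2.1}$$

Let $\varphi\colon H\to\mathbb Z$ be a homomorphism. Put $R_j=D(\ker\varphi)g$ if $\varphi(g)=j$, and $R_j=0$ if $j\notin\varphi(H)$. Then $R=\bigoplus R_j$ is a skew field or a twisted Laurent polynomial ring over one. So it is a principal ideal domain with skew field of fractions $D(H)$. Each $u\in D(H)$ thus has an *ascending expansion* $\sum_{j\ge j_0}u_j^+$ and a *descending expansion* $\sum_{j\le j_1}u_j^-$, with *terms* $u_j^\pm\in R_j$. These expansions are compatible with restricting $\varphi$ to subgroups.

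**Lemma 2.1.** *Let $\Phi$ be a finite subset of a $D(K)$-vector space. Then $\mathbb QK\,\Phi=\operatorname{Ind}_L^K(\mathbb QL\,\Phi)$ for all sufficiently large f.g. $L\le K$.*

*Proof.* Choose a basis, take $L$ so large that the coordinates of $\Phi$ lie in $D(L)$, and apply (2.1). ∎

An *affine $\Gamma$-space* is a left $D(\Gamma)$-vector space $A$ with an action $g\cdot a=ga+c(g)$, where $c\colon\Gamma\to A$ is a cocycle. Every $g\neq1$ has exactly one fixed point, namely $(1-g)^{-1}c(g)$. A point is *non-free* if its stabiliser is non-trivial.

A subgroup is *elliptic* if it fixes a point. By uniqueness of fixed points, this can be tested on f.g. subgroups. Amenable subgroups are elliptic, since their first $L^2$-Betti number vanishes. Two affine $\Gamma$-spaces are *equivalent* if they have the same elliptic subgroups. An invariant affine subspace is equivalent to the whole space.

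For a $\Gamma$-set $\Omega$, let $\mathbb Q\Omega$ have basis $[a]$, $a\in\Omega$, and put
$$M(\Omega)=\ker(\mathbb Q\Omega\to\mathbb Q).$$
This module is f.g. if $\Gamma$ is f.g. and $\Omega$ is cofinite. Note that $D\otimes_\Gamma\mathbb QO=0$ for every non-free orbit $O$.

**Lemma 2.2.** *Let $\Omega$ be a non-empty invariant subset of an affine $\Gamma$-space, and let $E=D(\Gamma)\otimes_\Gamma M(\Omega)$.*

(a) *The map $M(\Omega)\to E$ is injective.*

(b) *Let $F\subseteq E$ be a subspace spanned by elements of the form $[a]-[b]$. Then $M(\Omega)\cap F$ is spanned over $\mathbb Q$ by the elements $[a]-[b]$ that lie in $F$.*

Given $p\in\Omega$, we regard $E$ as an affine space with cocycle $g\mapsto[g\cdot p]-[p]$. It contains $\Omega$ via $a\mapsto[a]-[p]$.

*Proof.* (a) By direct limits, we may assume that $\Gamma$ is f.g. and $\Omega$ is cofinite. Choosing coordinates and clearing denominators on the right, we may assume $\Omega\subseteq\ell^2(\Gamma)^r$.

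Let $0\ne x=\sum\lambda_a[a]\in M(\Omega)$. Choose a Lipschitz function $f$ on $\ell^2(\Gamma)^r$, depending on finitely many coordinates, with $\sum\lambda_af(a)\neq0$. For $a,b\in\Omega$ the function $g\mapsto f(g^{-1}\cdot a)-f(g^{-1}\cdot b)$ is square-summable, because $g^{-1}\cdot a-g^{-1}\cdot b=g^{-1}(a-b)$. This defines a $\Gamma$-map $M(\Omega)\to\ell^2(\Gamma)\subseteq\mathcal U(\Gamma)$ that does not kill $x$. It factors through $E$.

(b) Let $\overline\Omega$ be the image of $\Omega$ in the affine space $E/F$. Then $D(\Gamma)\otimes_\Gamma M(\overline\Omega)=E/F$. Apply (a) to $\overline\Omega$. ∎

**Lemma 2.3.** *Let $S\le G$, and let $Z$ be f.g. and non-amenable. Let $V=\bigoplus_{x\in G/S}V_x$ be $Z$-invariant, where $V_x\subseteq xD(S)$ is a left $D(Z_x)$-subspace. If $p\in D$ and $p-gp\in V$ for all $g\in Z$, then $p\in V$.*

*Proof.* Put $c(g)=p-gp$, and let $s$ range over a finite generating set of $Z$. Choose $\sigma\in\mathcal N(S)$, invertible in $\mathcal U(S)$, such that every component satisfies $c(s)_x\sigma\in x\mathcal N(S)$. By Kesten's theorem, $\sum_s(1-s)^*(1-s)$ is invertible in $\mathcal N(G)$. Hence $p\sigma\in\mathcal N(G)$. Write its orthogonal components as $p_x\sigma\in x\mathcal N(S)$. Then
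$$p_{sx}-sp_x=c(s)_{sx}\in V_{sx},$$
and this vanishes on all but finitely many edges $(x,sx)$ of the Schreier graph.

On an infinite orbit, deleting the exceptional edges leaves finitely many components. The norm $\|p_x\sigma\|_2$ is constant on each. So $p_x=0$ for almost all $x$ in the orbit, and connectedness gives $p_x\in V_x$ throughout the orbit.

On a finite orbit, choose $1\ne g\in Z_x$. Then $p_x=(1-g)^{-1}c(g)_x\in V_x$. In both cases $p_x=0$ on orbits without exceptional edges. Thus $p\in V$. ∎

**Lemma 2.4.** *Let $H\le\Gamma$ and $r\ge1$. Let $A=D(\Gamma)^r$ be an affine $\Gamma$-space in which $B=D(H)^r$ is $H$-invariant. Let $T$ be the bipartite graph on $\Gamma\cdot B\sqcup\Gamma/H$ that joins $a$ to $gH$ when $a\in g\cdot B$. If $T$ is connected, then it is a tree, and all points outside $\Gamma\cdot B$ have cyclic stabilisers.*

*Proof.* A reduced path $a_0,g_1H,a_1,\dots,g_nH,a_n$ through distinct cosets writes $a_n-a_0$ as a sum of $n$ non-zero vectors from the independent spaces $g_iD(H)^r$. So $T$ has no cycles. Moreover, $c(g)=g\cdot0$ has exactly $d_T(0,g\cdot0)/2$ non-zero components in $\bigoplus gD(H)^r$.

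The stabiliser $Z$ of a point $p\notin\Gamma\cdot B$ acts freely on $T$, by uniqueness of fixed points. So $Z$ is free. If it is not cyclic, Lemma 2.3 gives $p\in\bigoplus gD(H)^r$. Then $c(g^n)=p-g^np$ has boundedly many components for $g\in Z$. This contradicts freeness of the action. ∎

## 3. An induction principle

Let $\mathcal C$ be a conjugation-invariant class of pairs $(\Gamma,A)$, where $A$ is an affine $\Gamma$-space. A cocycle belongs to $\mathcal C$ if its affine action does. Consider the following conditions.

- **(C1)** Membership depends only on the equivalence class of $A$, and holds if $\Gamma$ is elliptic. It holds for $\Gamma$ if and only if it holds for all f.g. subgroups of $\Gamma$.
- **(C2)** If $(\Gamma,A_1),(\Gamma,A_2)\in\mathcal C$, then $(\Gamma,A_1\times A_2)\in\mathcal C$.
- **(C3)** In the situation of Lemma 2.4, with $T$ connected, $(H,B)\in\mathcal C$ implies $(\Gamma,A)\in\mathcal C$.
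- **(C4)** Let $\Gamma\le H$, let $\varphi\colon H\to\mathbb Z$, and put $K=\Gamma\cap\ker\varphi$. A cocycle $c\colon\Gamma\to D(H)$ belongs to $\mathcal C$ if all the cocycles $c_j^\pm\colon K\to D$, $g\mapsto c(g)^\pm_j$, do.

**Theorem 3.1.** *A class satisfying (C1)–(C4) contains all pairs.*

We need a notion of complexity. Let $S$ be f.g. and $u\in D(S)$. Recursively, call $(u,S)$ a *block of rank at most $\alpha$* if the following holds for every non-zero $\varphi\colon S\to\mathbb Z$: each term of $u$ is a finite sum $\sum g_iu_i$, where $g_i\in G$ and the $(u_i,S_i)$ are blocks of rank less than the ordinal $\alpha$.

Conjugation and multiplication by non-zero rationals preserve ranks. Finite multisets of ordinals are well-ordered in such a way that replacing an element by finitely many smaller ones decreases the multiset.

**Lemma 3.2.** *Every element of $D$ is a finite sum $\sum g_iu_i$ with blocks $(u_i,S_i)$.*

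*Proof.* These sums form a $\mathbb QG$-bimodule $D'\supseteq\mathbb QG$. If $S$ is f.g., $u\in D(S)$, and all terms of $u$ lie in $D'$ for every non-zero $\varphi\colon S\to\mathbb Z$, then $(u,S)$ is a block.

Let $(u,S)$ and $(v,S')$ be blocks. A non-zero $\varphi$ on $\langle S,S'\rangle$ is non-zero on $S$ or on $S'$. So each term of $uv$ is a sum of translates of products of two blocks with a smaller multiset of ranks. By induction $uv\in D'$. Thus $D'$ is a ring.

Let $w=\sum g_iu_i\ne0$. We show $w^{-1}\in D'$ by induction on the multiset of ranks. We may assume $g_1=1$. Let $S$ be generated by all the $S_i$ and $g_i$, and let $\varphi\ne0$ on $S$. Either $\varphi$ is non-zero on some $S_i$, or it is non-constant on the $g_i$. In both cases every term of $w$ has an expression with a smaller multiset. So the lowest term of $w$ is invertible in $D'$, and all terms of the ascending expansion of $w^{-1}$ lie in $D'$. Replacing $\varphi$ by $-\varphi$ handles the descending expansion. Hence $w^{-1}\in D'$, and $D'=D$. ∎

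*Proof of Theorem 3.1.* A cocycle on a f.g. group spans a finite-dimensional space. By (C1) and (C2), it therefore suffices to treat non-zero cocycles $c\colon\Gamma\to D$ with $\Gamma$ f.g. Choose finitely many blocks $(u_i,S_i)$ with $c(\Gamma)\subseteq\sum\mathbb QGu_i$. We induct on their multiset of ranks, for all $\Gamma$ at once. Put $S=\langle S_i\rangle$ and $P=\sum\mathbb QSu_i\subseteq D(S)$.

*Step 1: reduction to one double coset.* We have $\sum\mathbb QGu_i=\bigoplus_{\Gamma xS}\mathbb Q\Gamma xP$, so $c$ splits as a finite sum of cocycles. By Lemma 2.3, a subgroup is elliptic for $c$ if and only if it is elliptic for every summand. By (C1) and (C2), we may assume $c(\Gamma)\subseteq\mathbb Q\Gamma xP$. Replacing $c$ by $cx^{-1}$ and conjugating the blocks, we may assume $x=1$.

*Step 2: coordinates.* For $s$ in a finite generating set of $\Gamma$, write $c(s)=\sum_{y\in\Sigma}yv_{s,y}$, with $\Sigma\subseteq\Gamma$ finite and $v_{s,y}\in P$. Let $S'=\Gamma\cap S$. Choose a basis $d_1,\dots,d_r$ of the left $D(S')$-span of the $v_{s,y}$. Their coordinate vectors $\tilde v_{s,y}$ lie in $D(S'')^r$ for some f.g. $S''\le S'$.

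The map $\pi\colon D(\Gamma)^r\to D$, $(a_i)\mapsto\sum a_id_i$, is injective on $\bigoplus_{\Gamma/S'}gD(S')^r$ by (2.1). So $c$ lifts to a cocycle $\tilde c$ with $\tilde c(s)=\sum y\tilde v_{s,y}$.

For $S''\le\Delta\le\Gamma$ and $x\in\Gamma$, let $h_\Delta(x)$ be the component of $\tilde c(x)\in\bigoplus_{\Gamma/\Delta}gD(\Delta)^r$ that lies in $D(\Delta)^r$. Then
$$h_\Delta(gx)=h_\Delta(g)+gh_\Delta(x)\qquad(g\in\Delta).$$
So $\tilde c_\Delta=h_\Delta|_\Delta$ and $c_\Delta=\pi\tilde c_\Delta$ are cocycles on $\Delta$. They are equivalent, by Lemma 2.3 applied to $V=\pi\big(\bigoplus gD(S')^r\big)$. Also $c_\Delta(\Delta)\subseteq\mathbb Q\Delta P$ and $c_\Gamma=c$.

Choose a finite connected subgraph $W$ of the Cayley graph of $\Gamma$ containing $1$, generators of $S''$, and all edges $(y^{-1},y^{-1}s)$. We prove $c_\Delta\in\mathcal C$ by an inner induction on the size of the finite set
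$$\Sigma_\Delta=\{g\in\Delta: gW\cap W\ne\emptyset\}.$$

*Step 3: reduction to $\Delta=\langle\Sigma_\Delta\rangle$.* Put $\Delta_0=\langle\Sigma_\Delta\rangle\supseteq S''$ and $B=D(\Delta_0)^r$. The increment of $h_\Delta$ along an edge $(x,xs)$ is $\sum_{xy\in\Delta}xy\,\tilde v_{s,y}$. For each $g=xy$ in this sum, the edge lies in $gW$.

So the increment vanishes outside $\Delta W$, and it lies in $B$ on the connected graph $\Delta_0W$. It follows that $B$ is $\Delta_0$-invariant, with cocycle $\tilde c_{\Delta_0}$, and that $h_\Delta(gW)\subseteq g\cdot B$ for $g\in\Delta$. Since the Cayley graph is connected, so is the graph of Lemma 2.4. By (C3) we may assume $\Delta=\Delta_0$.

*Step 4: expansion.* The group $H=\langle\Delta,S\rangle$ is f.g., and we may assume it is non-trivial. Choose $0\ne\varphi\colon H\to\mathbb Z$ and put $K=\Delta\cap\ker\varphi$. We check the hypothesis of (C4) for $c_\Delta$.

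Suppose $\varphi(S)\ne0$. On a f.g. subgroup of $K$, each $(c_\Delta)^\pm_j$ takes values in the $G$-module generated by the $u_i$ with $\varphi(S_i)=0$ and finitely many terms of the other $u_i$. The outer induction applies.

Suppose $\varphi(S)=0$. Then $S''\le K$ and $\Sigma_K\subsetneq\Sigma_\Delta$. So $(c_\Delta)^\pm_0=c_K$ belongs to $\mathcal C$ by the inner induction. If $j=\varphi(g)$ with $g\in\Delta$, then $(c_\Delta)^\pm_j$ is equivalent to the $g$-conjugate of $c_K$. For all other $j$ it is zero. ∎

**Lattices.** We record what the hypothesis of (C4) provides, assuming (C1) and (C2). These two conditions give closure under arbitrary products, since a finite-dimensional subspace of a product injects into a finite subproduct. Hence $A=D(H)$ belongs to $\mathcal C$ as a $K$-space.

The hypothesis of (C4) passes to subgroups. So when verifying (C4) we may assume that $\Gamma=K\rtimes\langle t\rangle$ is f.g., with $\varphi(t)>0$. Given $p\in A$, choose $0\ne Q\in R$ such that $\Lambda=RQ^{-1}$ contains $p$ and the values of $c$ on generators of $\Gamma$. Then $\Lambda$ is $\Gamma$-invariant. Grouping the spaces $R_jQ^{-1}$ into runs of length $\varphi(t)$ gives a decomposition into $D(K)$-subspaces
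$$\Lambda=\bigoplus_j\Lambda_j,\qquad t\Lambda_j=\Lambda_{j+1}.$$
The quotients $\Lambda/\Lambda_{>l}$ and $\Lambda/\Lambda_{<l}$ embed in products of the affine spaces of the $c_j^+$ and of the $c_j^-$, respectively. So **these quotients belong to $\mathcal C$ as $K$-spaces**. We call $\Lambda$ a *lattice*.

## 4. Homological vanishing

**Theorem 4.1.** *For every affine $\Gamma$-space $A$ and every $\Gamma$-module $V$,*
$$H_2(\Gamma;V\otimes M(A))=0\quad\text{and}\quad\operatorname{Tor}_1^\Gamma(D,V\otimes M(A))=0 .$$

If $A$ satisfies this conclusion and $A'$ is any affine $\Gamma$-space, then
$$H_1(\Gamma;V\otimes M(A')\otimes M(A))=0.\tag{4.1}$$
Indeed, $M(A')$ embeds in a sum of copies of $D$ by Lemma 2.2. By the first vanishing statement, the group in (4.1) then embeds in a sum of copies of $H_1(\Gamma;D\otimes V\otimes M(A))=0$.

*Proof of Theorem 4.1.* We verify (C1)–(C4) for the class of pairs satisfying the conclusion.

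(C1) Passage to subgroups is Shapiro's lemma, and the converse follows by direct limits. If $\Gamma\neq1$, deleting the free orbits changes $M(A)$ by a free summand. The remaining points correspond to the maximal elliptic subgroups. There is just one if $\Gamma$ is elliptic.

(C2) Use $0\to M(A_1)\otimes\mathbb QA_2\to M(A_1\times A_2)\to M(A_2)\to0$.

(C3) Since $T$ is a tree, $M(\Gamma\cdot B)=\operatorname{Ind}_H^\Gamma M(B)$. The quotient $M(A)/M(\Gamma\cdot B)$ is a sum of modules $\mathbb Q[\Gamma/C]$ with $C$ cyclic. For such $C$ we have $H_2(C;V)=0$, and $D$ is flat over $\mathbb QC$. Apply Shapiro's lemma.

(C4) Put $N=V\otimes M(A)$. Since $D$ is flat over $D(K)[t^{\pm1}]$,
$$\operatorname{Tor}_1^\Gamma(D,N)=D\otimes_{D(K)[t^{\pm1}]}\operatorname{Tor}_1^K(D(K),N)=0 .$$
Since $H_2(K;N)=0$, the Wang sequence gives $H_2(\Gamma;N)=H_1(K;N)^t$. Choose a lattice $\Lambda$. The group $K$ acts freely on $A\setminus\Lambda$, so $H_1(K;N)=H_1(K;V\otimes M(\Lambda))$.

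Let $\zeta$ be a $t$-invariant class. It comes from $H_1(K_0;V\otimes M(\Omega_0))$ for some f.g. $K_0\le K$ and some cofinite $K_0$-set $\Omega_0\subseteq\Lambda$. Choose $l$ such that $\Omega_0$ and $c(K_0)$ lie in degrees $[-l,l]$. Put $A^+=\Lambda/\Lambda_{>l}$ and $A'=\Lambda/\Lambda_{\le l}$, and let $K'\supseteq K_0$ be the stabiliser of $0\in A'$.

The $K'$-spaces $\Lambda_{\le l}$ and $A^+$ are isomorphic. So $\zeta$ comes from a class
$$\zeta'\in H_1(K';V\otimes M(\Lambda_{\le l}))=H_1(K';V\otimes M(A^+)).$$
This group is a summand of $H_1(K;V\otimes\mathbb QA'\otimes M(A^+))$, which injects into $H_1(K;V\otimes M(A^+))$ by (4.1). The image of $\zeta'$ there is the image of $\zeta=t^n\zeta$. For $n>2l$, the set $t^n\cdot\Omega_0$ maps to a single point of $A^+$. So this image is zero, and $\zeta=0$. ∎

## 5. Finite generation and an inequality

Let $\Gamma\ne1$ be f.g. and let $A$ be an affine $\Gamma$-space. Choose one stabiliser $Z_i$ from each non-free orbit, and put
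$$\kappa=\dim_{\mathbb Q}\operatorname{coker}\Big(\bigoplus H_2(Z_i;\mathbb Q)\to H_2(\Gamma;\mathbb Q)\Big),\qquad r=\dim_D\operatorname{coker}\Big(\bigoplus H_1(Z_i;D)\to H_1(\Gamma;D)\Big).$$

**Theorem 5.1.** *Every $Z_i$ is f.g., and*
$$\sum_i\big(b_1(Z_i)-1\big)+\kappa+r\le b_1(\Gamma)-1.\tag{5.1}$$

Once the $Z_i$ are known to be f.g., every summand is non-negative by local indicability. Let $\mathcal C$ be the class of pairs for which the theorem holds on every non-trivial f.g. subgroup. We verify (C1)–(C4).

### 5.1. Two tools

For a non-empty cofinite $\Omega\subseteq A$, put
$$\delta(\Gamma,\Omega)=\dim H_0(\Gamma;M(\Omega))-\operatorname{rk}\big(H_1(\Gamma;M(\Omega))\to H_1(\Gamma;M(A))\big)-\operatorname{rk}_D\big(D\otimes_\Gamma M(\Omega)\to D\otimes_\Gamma M(A)\big).$$
This is zero for the trivial group.

Suppose that $\Gamma\ne1$ and that the $Z_i$ are f.g. Let $\Omega$ have $n$ orbits, $f$ of them free, and let $\iota\colon H_1(\Gamma;\mathbb Q\Omega)\to H_1(\Gamma;\mathbb Q)$ be the natural map. By the long exact sequences, the three terms in $\delta$ are $n-1+\dim\operatorname{coker}\iota$, $\ \kappa+\dim\ker\iota$ and $r+f$. Hence
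$$\delta(\Gamma,\Omega)=b_1(\Gamma)-1-\kappa-r-\sum_{\text{non-free orbits in }\Omega}\big(b_1(Z_i)-1\big).\tag{5.2}$$
So (5.1) holds if $\delta(\Gamma,\Omega)\ge0$ for arbitrarily large cofinite $\Omega$. Orbits with cyclic stabiliser may be omitted.

Next fix $p\in A$, with stabiliser $Z$. For f.g. $Z_0\le Z$, let $A_{Z_0}$ be the $\Gamma$-set obtained by replacing the orbit $\Gamma/Z$ with $\Gamma/Z_0$. Then $\mathbb QA=\varinjlim\mathbb QA_{Z_0}$.

**Lemma 5.2.** *Let $K\le\Gamma$ satisfy $(K,A)\in\mathcal C$, and let $N\subseteq M(A)$ be a f.g. $K$-submodule. For large $Z_0$, the inclusion of $N$ lifts to a $K$-map $N\to\mathbb QA_{Z_0}$.*

*Proof.* By Lemmas 2.1 and 2.2, $N=\operatorname{Ind}_L^KN_0$, where $L$ is f.g. and $N_0\subseteq\mathbb Q\Omega_0$ for a cofinite $L$-set $\Omega_0$. The stabilisers in $L$ are f.g., so $\mathbb Q\Omega_0$ is a finitely presented $L$-module. Its inclusion in the direct limit therefore lifts. ∎

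### 5.2. Conditions (C1)–(C3)

Condition (C1) is immediate. For (C2), the stabilisers for $A_1\times A_2$ are those of the groups $Z_i$ for $A_1$ acting on $A_2$. Add the inequalities (5.1) for $(\Gamma,A_1)$ and all $(Z_i,A_2)$. Dimensions of cokernels are subadditive under composition, so this gives (5.1) for the product.

For (C3), let $\Gamma'\le\Gamma$ be f.g. Points outside $\Gamma\cdot B$ have cyclic stabilisers and can be ignored. Take an arbitrarily large $\Gamma'$-cofinite subtree of $T$. Let $\Omega$ be its set of vertices in $\Gamma\cdot B$. For each of its other vertices $v$, let $\Omega_v\subseteq\Omega$ be the set of neighbours of $v$. Summing over orbit representatives,
$$M(\Omega)=\bigoplus_v\operatorname{Ind}_{\Gamma'_v}^{\Gamma'}M(\Omega_v).$$
In particular, each $M(\Omega_v)$ is f.g. over $\Gamma'_v$.

Let $p\in\Omega$ have stabiliser $Z$ in $\Gamma'$. By Lemma 5.2, the inclusion of $M(\Omega)$ lifts to a $\Gamma'$-map $\sigma$ into $\mathbb QA_{Z_0}$. After enlarging $Z_0$, we have $\sigma([g\cdot p]-[p])=[gZ_0]-[Z_0]$ for generators $g$ of $\Gamma'$, and hence for all $g$. Taking $g\in Z$ gives $Z=Z_0$.

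Choose a finite non-empty $\Phi_v\subseteq\Omega_v$ such that $M(\Phi_v)$ generates $M(\Omega_v)$. Any two translates of $\Phi_v$ are then joined by a chain of intersecting translates. So $\Gamma'_v$ is generated by the elements $g$ with $g\cdot\Phi_v\cap\Phi_v\ne\emptyset$.

If $H_v$ is generated by finitely many of these elements, then $\mathbb QH_v\,M(\Phi_v)=M(H_v\cdot\Phi_v)$. For large $H_v$, Lemmas 2.1 and 2.2 give $M(\Omega)=\bigoplus_v\operatorname{Ind}_{H_v}^{\Gamma'}M(H_v\cdot\Phi_v)$. By Shapiro's lemma,
$$\delta(\Gamma',\Omega)\ge\sum_v\delta(H_v,H_v\cdot\Phi_v)\ge0.$$

### 5.3. Condition (C4): finite generation

Let $\Gamma=K\rtimes\langle t\rangle$ be generated by $t$ and $s_1,\dots,s_k\in K$. We may assume $K\ne1$. Fix $p\in A$ with stabiliser $Z$, and a lattice $\Lambda\ni p$. Put $\Omega=\Gamma\cdot p$. We will cut a path representing an element of $Z$ into pieces of bounded height.

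*Step 1: low and high moves.* A Cayley graph edge $(g,gs)$ has *level* $j$ if $g\in Kt^j$. Put $\partial(g,gs)=[gs\cdot p]-[g\cdot p]$. Let
$$E=D(K)\otimes_KM(\Omega),\qquad E'=D(\Gamma)\otimes_\Gamma M(\Lambda).$$
Let $F_I\subseteq E$ be the $D(K)$-span of the boundaries of edges with level in $I$, and let $F'_I$ be its image in $E'$. The space $E$ is a f.g. module over $D(K)[t^{\pm1}]$; let $E_{\rm tor}$ be its torsion submodule. For large $C$:

- (a) $F_{\le C}\cap F_{\ge0}=F_{[0,C]}$;
- (b) $F_{\le0}\cap F_{\ge C}\subseteq E_{\rm tor}\subseteq F_{[0,C]}$;
- (c) $F'_{\le0}\cap F'_{\ge C}=0$;
- (d) for edges of level $0$, the vector $gs\cdot p-g\cdot p\in\Lambda$ lies in degrees $(-C,C)$.

For (a), the relations among the edge boundaries are spanned by $t$-translates of finitely many relations. For large $C$, each translate lies entirely in levels $\le C$ or entirely in levels $\ge0$. For (b) and (c), both $E/E_{\rm tor}$ and the image of $E$ in $E'$ are free over $D(K)[t^{\pm1}]$, so we can compare degrees. Also $E_{\rm tor}$ is $t$-invariant and finite-dimensional over $D(K)$. Statement (d) holds because there are finitely many $K$-orbits of edges of level $0$.

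Put $J=3C$ and $F=F_{<0}+F_{\ge J}$. By (b),
$$F\cap F_{\le2C}=F_{<0},\qquad F\cap F_{\ge C}=F_{\ge J}.\tag{5.3}$$
Call $[a]-[b]\in M(\Lambda)$ a *low move* if it lies in $F'_{<0}$, and a *high move* if it lies in $F'_{\ge J}$.

*Step 2: a tree.* Let $\mathcal T$ be the bipartite graph whose edges form the image of $\Omega$ in the affine $K$-space $E/F_{[C,2C]}$. Its two vertex sets are the images of $\Omega$ in $E/F_{\ge C}$ and $E/F_{\le2C}$.

The endpoints of a Cayley edge give edges of $\mathcal T$ with a common vertex, so $\mathcal T$ is connected. A 1-cycle of $\mathcal T$ lifts to an element of $M(\Omega)$ lying in $F_{\ge C}\cap F_{\le2C}=F_{[C,2C]}$. By Lemma 2.2(b), the cycle is zero. So $\mathcal T$ is a tree.

*Step 3: a window.* For $N>J$, put
$$L=\langle t^js_it^{-j}:|j|\le N\rangle,\qquad\Omega_0=L\cdot\{t^j\cdot p:|j|\le N\},\qquad E_0=D(L)\otimes_LM(\Omega_0).$$
Let $F_0\subseteq E_0$ be spanned by the boundaries of the edges starting at $t^j$, for $j\in[-N,0)\cup[J,N)$. As $N\to\infty$, these spaces have direct limits $E$ and $F$.

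The $D(K)$-chains in levels $[0,J)$ with boundary in $F$ form a finite-dimensional space. Choose a basis of it in reduced echelon form. Fix $N$ so large that these basis vectors have coordinates in $D(L)$ and boundaries in $F_0$.

A chain in this space with coordinates in $\mathbb QK$ is a $\mathbb QK$-combination of the basis. By (2.1), it is a sum of $K$-translates of chains with coordinates in $\mathbb QL$ and boundary in $F_0$. Lemma 2.2(b) now gives:

> $(*)$ If $\gamma$ is a finite rational chain in levels $[0,J)$ and $\partial\gamma\in F$, then $\partial\gamma$ is a $\mathbb QK$-combination of elements $[x]-[y]\in F_0$ with $x,y\in\Omega_0$.

*Step 4: splitting into moves.* Let $\Omega^\sharp$ be the union of $\Omega_0$ and the $L$-non-free points of $\Lambda$. We claim that any $x,y$ as in $(*)$ are joined by a chain of low and high moves within $\Omega^\sharp$.

Let $\widehat\Omega$ be the union of $\Omega_0$ and the non-free points of the affine $L$-space $E_0$. The natural affine maps $E_0\to E\to\Lambda$ send $\widehat\Omega$ into $\Omega^\sharp$.

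The map $E_0\to D(L)\otimes_LM(\widehat\Omega)$ is onto, since only non-free orbits were added. It has the left inverse $[a]-[b]\mapsto a-b$, so it is an isomorphism. Theorem 4.1 gives $\operatorname{Tor}_1^L(D,M(\widehat\Omega))=0$. It follows that
$$\operatorname{Tor}_1^L(D,\mathbb QO)=0\quad\text{for every orbit }O\subseteq E_0\setminus\Omega_0.\tag{5.4}$$

For a coset $\beta$ of $F_0$ that meets $\Omega_0$, let $\beta_0$ be the set of points of $\beta\cap\widehat\Omega$ that map to edges of $\mathcal T$. It contains $\beta\cap\Omega_0$. The inclusions
$$\bigoplus_\beta M(\beta_0)\subseteq\bigoplus_\beta M(\beta)\subseteq M(E_0)$$
remain injective after applying $D(L)\otimes_L-$. For the first this follows from (5.4), and for the second from Theorem 4.1 for $E_0/F_0$. Thus $D(L)\otimes_L\bigoplus_\beta M(\beta_0)$ embeds in $D(L)\otimes_LM(\widehat\Omega)=E_0$.

Now let $\beta$ be the coset containing $x$ and $y$. Suppose that an edge $e$ of the geodesic between their images in $\mathcal T$ is not in the image of $\beta_0$. If $1\ne g\in L_\beta$ fixed $e$, then the fixed point of $g$ in $\beta$ would map to $e$ and so lie in $\beta_0$. Hence $e$ has trivial stabiliser in $L_\beta$.

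Count the signed crossings of the edges $g\cdot e$, $g\in L_\beta$, by geodesics between midpoints of edges. This defines an $L_\beta$-map $\lambda\colon M(\beta_0)\to\mathbb QL_\beta$. It is non-zero on $[x]-[y]$. It kills $[a]-[b]$ whenever the edges of $a$ and $b$ share a vertex.

Extend $\lambda$ equivariantly to the orbit of $\beta$, by zero to the other cosets, and then to a $D(L)$-linear functional on $E_0$. It kills every Cayley edge boundary in the spanning set of $F_0$. This contradicts $[x]-[y]\in F_0$.

So every edge of the geodesic lifts to $\beta_0$. By (5.3), consecutive lifts differ by a vector that maps into $F_{<0}$ or $F_{\ge J}$. Since $E_0=D(L)\otimes_LM(\widehat\Omega)$, their images in $\Lambda$ differ by a low or a high move. This proves the claim.

*Step 5: finitely many orbits suffice.* In a shortest chain, the moves are non-zero and alternate in type. So the chain lies in the set $\Theta$ consisting of $\Omega_0$ and those points of $\Omega^\sharp$ that admit both a non-zero low move and a non-zero high move within $\Omega^\sharp$. We show that $\Theta$ is $L$-cofinite.

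Put $A_1=\Lambda/\Lambda_{<C}$ and $A_2=\Lambda/\Lambda_{>2C}$. Both belong to $\mathcal C$, and $\Lambda$ embeds in $A_1\times A_2$. By (d), low moves stay in a fibre over $A_1$, and high moves stay in a fibre over $A_2$.

Choose non-zero elements $[a]-[b]\in M(\Omega^\sharp)$ from distinct $L$-orbits of fibres over $A_i$. By Lemma 2.2 and Theorem 4.1 for $A_i$, they are independent in $D\otimes_LM(\Lambda)$. But $D\otimes_LM(\Omega^\sharp)$ is a quotient of the finite-dimensional space $D\otimes_LM(\Omega_0)$. So there are only finitely many such orbits. Hence $\Theta\setminus\Omega_0$ embeds in the non-free part of $O_1\times O_2$, for some cofinite $L$-sets $O_i\subseteq A_i$.

Let $P=\mathbb Q[A_1\times A_2]/(M(A_1)\otimes M(A_2))$. By (4.1), $H_1(L;\mathbb Q[A_1\times A_2])$ embeds in $H_1(L;P)$. The sequence $0\to M(A_1)\to P\to\mathbb QA_2\to0$ shows that the kernel of
$$H_1(L;P)\to H_1(L;\mathbb QA_1)\oplus H_1(L;\mathbb QA_2)$$
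has dimension at most $\kappa(L,A_1)$. Since $(L,A_i)\in\mathcal C$, we get
$$\dim H_1(L;\mathbb Q[O_1\times O_2])\le\kappa(L,A_1)+\dim H_1(L;\mathbb QO_1)+\dim H_1(L;\mathbb QO_2)<\infty .$$
Each non-free orbit in $O_1\times O_2$ has f.g. stabiliser, so it contributes at least $1$ to the left side. Thus $\Theta$ is cofinite.

*Step 6: conclusion.* Let $N_1=\mathbb QK\,M(\Theta)$, a f.g. $K$-module. Lemma 5.2 gives a $K$-equivariant lift $\sigma\colon N_1+t^JN_1\to\mathbb QA_{Z_0}$. After enlarging $Z_0$, we may assume that

- $\sigma(t^Jx)=t^J\sigma(x)$ for all $x\in N_1$;
- $\sigma\partial(g,gs)=[gsZ_0]-[gZ_0]$ for all edges in levels $[0,J)$.

By $K$-equivariance, these amount to finitely many conditions.

Let $g\in Z$. Write a path from $1$ to $g$ as $\gamma=\sum_nt^{nJ}\gamma_n$, with each $\gamma_n$ in levels $[0,J)$. Since $\partial\gamma=0$, each $\partial\gamma_n$ lies in $F$. By $(*)$ and Steps 4 and 5, $\partial\gamma_n=x_n+y_n$, where $x_n,y_n\in N_1$ are combinations of low and high moves, respectively. We take both to be zero when $\gamma_n=0$.

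The element $\sum_{m<n}t^{mJ}\partial\gamma_m+t^{nJ}x_n$ lies in both $F'_{<nJ}$ and $F'_{\ge(n+1)J}$. By (c) and Lemma 2.2, it is zero in $M(\Lambda)$. Subtracting consecutive equations gives $y_n+t^Jx_{n+1}=0$. Therefore
$$[gZ_0]-[Z_0]=\sum_nt^{nJ}\sigma(x_n+y_n)=\sum_nt^{nJ}\sigma(y_n+t^Jx_{n+1})=0 .$$
So $Z=Z_0$ is finitely generated.

### 5.4. Condition (C4): the inequality

Now let $\Omega\subseteq A$ be any non-empty cofinite $\Gamma$-set. Choose a finite $\Phi\subseteq\Omega$ that meets every orbit and contains a point $p$ together with $t\cdot p$ and all $s_i\cdot p$. Let $x_1,\dots,x_m$ be a basis of $M(\Phi)$. Put
$$K_n=\langle t^js_it^{-j}:|j|\le n\rangle,\qquad\Omega_n=K_n\cdot\bigcup_{|j|\le n}t^j\cdot\Phi .$$
The elements $t^jx_i$ with $|j|\le n$ generate $M(\Omega_n)$ over $K_n$.

Let $T_0=H_0(K;M(\Omega))$, and let $T_1$ be the image of $H_1(K;M(\Omega))$ in $H_1(K;M(A))$. Let $\rho_0$ and $\rho_1$ be their ranks over $\mathbb Q[t^{\pm1}]$. Let $d$ be the third term in $\delta(\Gamma,\Omega)$. We estimate the three terms in $\delta(K_n,\Omega_n)$.

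- There are $m-\rho_0$ independent $\mathbb Q[t^{\pm1}]$-relations among the $x_i$ in $T_0$. Each has $2n-O(1)$ translates that hold in $H_0(K_n;M(\Omega_n))$. So the first term is at most $2n\rho_0+O(1)$.
- Translating $\rho$ independent elements of $T_1$ shows that the second term is at least $2n\rho-O(1)$, for any finite $\rho\le\rho_1$.
- Some $d$ of the $x_i$ are independent in $D\otimes_\Gamma M(A)$. Their $t$-translates are $D(K)$-independent by (2.1). So the third term is at least $2nd$.

Since $\delta(K_n,\Omega_n)\ge0$, we obtain $\rho_0\ge\rho_1+d$.

By Theorem 4.1, $H_2(\Gamma;M(A))=0$, so $t-1$ is injective on $T_1$. Hence $\dim T_1/(t-1)T_1\le\rho_1$. Since $T_0$ is f.g., $\dim T_0/(t-1)T_0-\dim T_0^t=\rho_0$. The Wang sequence now gives
$$\delta(\Gamma,\Omega)\ge\dim T_0/(t-1)T_0-\dim T_0^t-\dim T_1/(t-1)T_1-d\ge\rho_0-\rho_1-d\ge0 .$$
This proves (C4), and Theorem 5.1 follows from Theorem 3.1. ∎

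### 5.5. Proofs of Theorem C and Corollary D

For any affine $G$-space $A$, Theorem 4.1 and dimension shifting give $\operatorname{Tor}_n^G(D,M(A))=0$ for all $n\ge1$. So
$$\bigoplus_iH_n(Z_i;D)\to H_n(G;D)\tag{5.5}$$
is injective for $n=1$ and bijective for $n\ge2$.

Take $A=D\otimes_GM(G)$, with cocycle $g\mapsto[g]-[1]$. The orbit map induces a map $D\otimes_GM(G)\to D\otimes_GM(A)$, which is split by $[a]-[b]\mapsto a-b$. Thus $H_1(G;D)$ injects into $D\otimes_GM(A)$, and (5.5) is zero for $n=1$. So $b_1^{(2)}(Z_i)=0$ and $r=b_1^{(2)}(G)$. Theorem 5.1 now gives Theorem C and the inequality in Corollary D.

Let $1\ne H\le G$ be f.g. and *$L^2$-compressed*, meaning that $b_1^{(2)}(H)\le b_1^{(2)}(H')$ for all f.g. $H'$ with $H\le H'\le G$. We must show that $H$ is *$L^2$-independent*, meaning that $H_1(H;D)\to H_1(G;D)$ is injective.

The cokernel of this map is $A=D\otimes_GM(G/H)$. Give it the cocycle $g\mapsto[gH]-[H]$. The stabiliser $Z$ of $0$ contains $H$ and is f.g. The map $A\to D\otimes_GM(G/Z)$ is an isomorphism, so $H$ and $Z$ have the same image in $H_1(G;D)$. By (5.5), this image has dimension $b_1^{(2)}(Z)\ge b_1^{(2)}(H)$. ∎

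## 6. Towers

The first lemma is standard [H, W].

**Lemma 6.1.**

(a) *Every map from a finite connected 2-complex $P$ to $Y$ factors, up to homotopy, through a $\mathbb Z$-tower $X\to Y$ with $b_1(X)\le b_1(P)$.*

(b) *If $W$ is a finite connected subcomplex of a regular covering of $Y$ with locally indicable deck group, then $W\to Y$ is a $\mathbb Z$-tower.*

*Proof.* (a) We may take $P$ to be simplicial, and the map to be transverse to the centres of the 2-cells. After a homotopy, $P$ is then a finite union of connected sets, each mapped into an open 2-cell or into a small subset of the 1-skeleton. So the smallest subcomplex carrying a lift of $P$ to any tower has a bounded number of cells.

Let $X$ be this subcomplex. If $H^1(X;\mathbb Z)\to H^1(P;\mathbb Z)$ has a kernel, lift to the corresponding infinite cyclic cover and repeat. This cover has no section, so the number of cells increases. Hence the process stops.

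(b) Let $Q$ be generated by the finitely many deck transformations $g$ with $gW\cap W\ne\emptyset$. The image of $W$ in $Y$ is $QW/Q$. If $Q=1$, then $W$ embeds. Otherwise, let $K$ be the kernel of an epimorphism $Q\to\mathbb Z$. Then $W$ lifts to the infinite cyclic cover $QW/K$, and $K$ contains fewer such elements $g$. Induct. ∎

**Lemma 6.2.** *Suppose $b_2^{(2)}(Y)=0$. Then $Y$ is aspherical. Let $W$ be a finite connected subcomplex of a covering $\overline Y$ of $Y$, and let $X\to W$ be a $\mathbb Z$-tower with $\chi(X)>0$. Then $X$ is acyclic, $X\to Y$ is null-homotopic, and $X$ is a $\mathbb Z$-tower over a finite subcomplex of $\widetilde Y$.*

*Proof.* The complex $\widetilde Y$ has no non-zero square-summable 2-cycle. So it is contractible, and $\pi_1Y$ is torsion-free. Put $H=\pi_1\overline Y$. Then $H_2(\overline Y;\mathcal L)=0$ for $\mathcal L=\ell^2(H)$, and for $\mathcal L=\mathbb FH$ with $\mathbb F$ any field.

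This vanishing passes to subcomplexes. It also passes to infinite cyclic covers: divide a non-zero cycle by the largest possible power of $t-1$, and set $t=1$. Hence $H_2(X;\mathcal L)=0$.

If $\pi_1X$ had non-trivial image in $H$, the image would be infinite. Taking von Neumann dimensions with $\mathcal L=\ell^2(H)$ would then give $\chi(X)\le0$. So the image is trivial, and $X\to Y$ is null-homotopic. Now $H_2(X;\mathbb F)=0$ for all fields $\mathbb F$, and $\chi(X)>0$ forces $X$ to be acyclic.

Finally, lift $X$ to $\widetilde Y$ and pull the tower back along $\widetilde Y\to\overline Y$. The images of $X$ in the pulled-back stages form the required $\mathbb Z$-tower. ∎

*Proof of Theorem A.* "Only if" is contained in Lemma 6.2. Conversely, assume that every $\mathbb Z$-tower with $\chi>0$ is null-homotopic. Lemma 6.1(a) with $P=S^2$ shows that $Y$ is aspherical. We may assume $G=\pi_1Y\ne1$.

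Let $1\ne Z\le G$ be f.g., and let $h(Z)$ be the rank of $H_2(Z;\mathbb Q)\to H_2(G;\mathbb Q)=H_2(Y;\mathbb Q)$. Take finitely many generators of $Z$ and a sufficiently large finite set of relators. The resulting complex $P$ maps to $Y$ with $\pi_1$-image $Z$. It has $b_1(P)=b_1(Z)$, and its image in $H_2(Y;\mathbb Q)$ has dimension $h(Z)$.

The tower $X\to Y$ given by Lemma 6.1(a) is not null-homotopic. Hence
$$0\ge\chi(X)\ge1-b_1(Z)+h(Z).$$
In particular, $G$ is locally indicable. With $Z_i$ as in Theorem C, and $\kappa$ the dimension of the cokernel there,
$$b_2(Y)\le\kappa+\sum_ih(Z_i)\le\kappa+\sum_i\big(b_1(Z_i)-1\big)\le b_1(Y)-1-b_1^{(2)}(G).$$
Thus $b_2^{(2)}(Y)=\chi(Y)+b_1^{(2)}(G)\le0$. ∎

*Proof of Theorem B.* (1) By Theorem A and its proof, $b_2^{(2)}(Y)=0$ and $\pi_1Y$ is locally indicable. Let $W$ be a finite connected subcomplex of any covering of $Y$. Let $X\to W$ be a $\mathbb Z$-tower with $\chi(X)>0$. By Lemmas 6.2 and 6.1(b), $X$ is a $\mathbb Z$-tower over $Y$, so it is contractible. Thus $W$ inherits the hypothesis. Induct on the length of the tower.

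(2) Let $W$ be a finite connected subcomplex of a covering of $Y$, with $\pi_1W$ locally indicable. Let $X'\to W$ be a $\mathbb Z$-tower with $\chi(X')>0$. By Lemma 6.2, $X'$ is acyclic. Its f.g. perfect fundamental group therefore has trivial image in $\pi_1W$. Since $H^2(X';\pi_2W)=0$, the map $X'\to W$ is null-homotopic. Theorem A gives $b_2^{(2)}(W)=0$.

By induction, $b_2^{(2)}(X)=0$ for a tower of the first kind. Lemma 6.2, applied to the identity of $X$, shows that $\chi(X)\le0$ or $X$ is contractible.

A tower of the second kind is a $\mathbb Z$-tower by Lemma 6.1(b). If $\chi(X)>0$, then $X$ is acyclic by Lemma 6.2. So $\pi_1X$ is perfect, hence trivial, and $X$ is contractible.

(3) "Only if" is immediate. For "if", Lemma 6.2 shows that all $\mathbb Z$-towers over $Y$ are non-positive. Now apply (1). ∎
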